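# Distance sets in high dimensions: intervals and pins at dimension d/2 + o(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the distance set of a Borel set $E\subset\mathbb R^d$ contains an interval if $\dim_H E>\frac d2+\frac C{\log d}$. For large $d$ this is the first improvement of the Mattila–Sjölin threshold $\frac{d+1}2$. We also prove that some pinned distance set has positive measure if $\dim_HE>\frac d2+Cd^{-c}$. Both thresholds are optimal up to an additive $o(1)$. For measures of dimension at most $\frac d2+1$, we determine the decay exponent of spherical Fourier averages to the same accuracy.

## 1. Introduction

Write $\Delta(E)=\{|x-y|:x,y\in E\}$ and $\Delta_x(E)=\{|x-y|:y\in E\}$. Falconer [F] showed that $\Delta(E)$ can be null when $\dim_HE<d/2$. His conjecture asserts that it has positive measure when $\dim_HE>d/2$. Hofmann and Iosevich [HI] proved the planar conjecture for almost every elliptical norm by averaging Mattila's integral. OpenAI [O] recently proved the conjecture in all dimensions; see also [BIY, ILLLR].

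That theorem concerns the measure of the unpinned distance set. The thresholds known for the standard stronger conclusions exceed $d/2$ by an amount that does not tend to zero. The table lists the records for $d\ge4$; see [PP] for their history.

| Conclusion | Best previous threshold | This paper |
|---|---|---|
| $\Delta(E)$ contains an interval | $\frac d2+\frac12$ (Mattila–Sjölin [MS]) | $\frac d2+o(1)$ |
| Some $\Delta_x(E)$ has positive measure | $\frac d2+\frac14-\frac1{8d+4}$ (Du–Ou–Ren–Zhang [DORZ]) | $\frac d2+o(1)$ |
| Some $\Delta_x(E)$ contains an interval | $\frac d2+\frac34+\frac3{8d-4}$ (Borges–Ou–Pasquariello, see [PP]) | $\frac d2+\frac12+o(1)$ |

There are absolute constants $C,c,d_0>0$ such that the next three theorems hold for $d\ge d_0$, with
$$\varepsilon_d=\frac C{\log d},\qquad \eta_d=Cd^{-c}.$$

**Theorem 1.** *Let $E\subset\mathbb R^d$ be a Borel set.*

*(a) If $\dim_HE>\frac d2+\varepsilon_d$, then $\Delta(E)$ contains an interval.*

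*(b) If $\dim_HE>\frac d2+\eta_d$, then $\Delta_x(E)$ has positive Lebesgue measure for some $x\in E$.*

*(c) If $\dim_HE>\frac{d+1}2+\eta_d$, then $\Delta_x(E)$ contains an interval for some $x\in E$.*

By a linear change of variables, the same holds for every ellipsoidal norm.

An *$\alpha$-measure* is a positive Borel measure $\mu$ on the closed unit ball with $\mu(B(x,r))\le r^\alpha$ for all $x,r$. Its mass is $\|\mu\|$. Theorem 1 follows from two Fourier estimates.

**Theorem 2.** *Let $\alpha,\beta\in[\frac d2-1,\frac d2+1]$, let $\mu$ be an $\alpha$-measure, and let $\nu$ be a $\beta$-measure. For $R\ge1$,*
$$\int_R^{2R}\Big|\iint e^{\pi i\rho|x-y|^2}d\mu(y)\,d\nu(x)\Big|\,d\rho\lesssim R^{\frac{d-\alpha-\beta}2+\varepsilon_d}\,(\|\mu\|\|\nu\|)^{1/2},\tag{1}$$
$$\int_R^{2R}\!\!\int\Big|\int e^{\pi i\rho|x-y|^2}d\mu(y)\Big|^2d\nu(x)\,d\rho\lesssim R^{d-\alpha-\beta+\eta_d}\|\mu\|.\tag{2}$$

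Put $\sigma_\mu(r)=\int_{S^{d-1}}|\hat\mu(r\omega)|^2d\omega$. The best previous decay exponents for $\sigma_\mu$ in our range were $\min(\alpha,\frac{d-1}2)$, due to Mattila [M], and $\alpha-\frac\alpha d$ for $\alpha>\frac d2$, due to Du and Zhang [DuZ]. The exponent cannot exceed $\alpha$. At $\alpha=d/2$ this left a gap of $\frac12$.

**Theorem 3.** *If $0<\alpha\le\frac d2+1$, every $\alpha$-measure satisfies*
$$\sigma_\mu(r)\lesssim r^{-\alpha+\varepsilon_d}\qquad(r\ge1).$$
*Hence Mattila's integral $\int_1^\infty\sigma_\mu(r)^2r^{d-1}dr$ is finite when $\alpha>\frac d2+\varepsilon_d$. Also, if $A,B$ are Borel sets with $\dim_HA+\dim_HB>d+\varepsilon_d$, then $A-gB$ has positive measure for almost every $g\in O(d)$.*

**Limitations.** We do not reach the exact threshold $d/2$ in Theorem 1(a) or (b). The constant $d_0$ is effective but very large, and we obtain nothing new in low dimensions. Some loss in (1) and Theorem 3 is necessary: at $\alpha=\frac d2+1$ the examples of Lucà and Rogers [LR] force $\varepsilon_d\ge2/d$.

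**Method.** The proof does not use [O] or restriction theory. It resembles the circle method, and it allows losses $R^C$ provided that $C$ is independent of $d$.

In Section 3, the Balog–Szemerédi–Gowers theorem reduces the problem to $R^C$ approximate groups $G$, each with an approximate annihilator $S$. On such a group, the phases $e^{\pi i\rho|y|^2}$ and $e^{\pi i\rho'|y|^2}$ give almost orthogonal contributions unless $(\rho-\rho')G$ is covered by few translates of $S$.

Section 4 shows that these resonances are rare. Many resonances would generate a whole interval of them, by a sum-product argument. An entropy argument would then produce a subspace of dimension about $d/10$ that is almost orthogonal to itself. Section 5 sums over the groups, and Section 6 deduces the theorems.

## 2. Notation and the main proposition

The letter $C$ denotes an **absolute** constant, independent of $d$, which may change between occurrences. Constants implicit in $\lesssim$ may depend on $d$ and on fixed exponents, but not on $R$ or the sets involved. We take $R$ so large that every constant of this second kind is at most $R$. Throughout, $a,b\ge10$ and $0<\varepsilon\le\frac1{10}$.

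We write $|X|$ for Lebesgue measure, $B_r$ for the open ball of radius $r$ about $0$, and $\mathcal Ff=\hat f=\int f(y)e^{-2\pi iy\cdot\xi}dy$. Unmarked norms of functions and operators are $L^2$ norms. Set
$$v=R^{-d/2}.$$

Write $X\prec_tY$ if $X$ is covered by at most $R^t$ translates of $Y$. The exponents add under composition of this relation and under sumsets. We use *Ruzsa's covering lemma*: if $|Z|>0$ and $|X+Z|\le R^t|Z|$, then $X\prec_tZ-Z$. To prove it, take a maximal disjoint family of sets $x+Z$ with $x\in X$.

Define the unitary operators
$$W_\rho f=\mathcal F\big(e^{\pi i\rho|\cdot|^2}f\big),\qquad U_\rho f(x)=\rho^{d/2}\!\int e^{\pi i\rho|x-y|^2}f(y)\,dy=\rho^{d/2}e^{\pi i\rho|x|^2}W_\rho f(\rho x).$$
The bilinear form $\mathcal B_\rho(f,g)=\int (U_\rho f)g$ is symmetric.

Call $E\subset B_2$ *admissible* if it is a union of half-open grid cubes of side $1/R$ and
$$|E\cap B(x,r)|\le R^6v\,r^{d/2}\quad\text{for all }x\text{ and }r>0.\tag{3}$$
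In particular $|E|\le R^7v$. Sums over $\rho$ run over the points of $[R,2R]$ in a fixed, arbitrary coset of $\mathbb Z$.

**Proposition 4.** *Let $E,F$ be admissible, $f\in L^2(E)$ and $g\in L^2(F)$.*

*(i) If $d\ge\varepsilon^{-C}$, then $\sum_\rho\|1_FU_\rho f\|^2\lesssim R^{3\varepsilon}\|f\|^2$.*

*(ii) If $d\ge e^{C/\varepsilon}$, then $\sum_\rho|\mathcal B_\rho(f,g)|\lesssim R^{3\varepsilon}\|f\|\|g\|$.*

Unitarity alone gives these bounds with $R$ in place of $R^{3\varepsilon}$.

## 3. Dual pairs

For sets of finite measure put $N(X,\Omega)=\|1_\Omega\mathcal F1_X\|$. This quantity is symmetric. In each variable it is translation invariant, monotone and subadditive. The operator is Hilbert–Schmidt, so its norm is attained. Thus $N(X,\Omega)^2=\int_X|\phi|^2$ for some $\phi$ with $\|\phi\|=1$ and $\hat\phi$ supported in $\Omega$.

**Lemma 5.** *We have*
$$N(X,\Omega)^8\le|\Omega|^3\,\|1_X*1_X\|^2,\tag{4}$$
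$$N(X,\Omega)^2N(X',\Omega')^2\le|X-X'|\,\sup_\xi|\Omega\cap(\xi-\Omega')|.\tag{5}$$

Inequality (4) is the additive-energy bound of Dyatlov and Zahl [DyZ].

*Proof.* Let $\phi,\phi'$ be extremal for the two pairs. Since $\|\phi\|_\infty\le|\Omega|^{1/2}$,
$$N(X,\Omega)^2\le\|\widehat{1_X\phi}\|_4\|\hat\phi\|_{4/3}\le|\Omega|^{1/2}\|1_X*1_X\|^{1/2}|\Omega|^{1/4}.$$
This is (4). The left side of (5) is at most $\int_{X-X'}\|\phi\,\phi'(\cdot-z)\|^2dz$. By Plancherel, and Cauchy–Schwarz in the resulting convolution, the integrand is at most $\sup_\xi|\Omega\cap(\xi-\Omega')|$. ∎

We use the Balog–Szemerédi–Gowers theorem, combined with the Plünnecke–Ruzsa inequalities, in the following form [TV, Chapters 2 and 6]. Suppose a finite set $A\subset\mathbb Z^d$ has at least $(\#A)^3/K$ additive quadruples, where $K\ge2$. Then there is $A'\subset A$ with $\#A'\ge K^{-C}\#A$ such that $D=A'-A'$ has at most $K^C\#A$ elements and $D+D$ is covered by $K^C$ translates of $D$. The constant does not depend on $d$.

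**Lemma 6.** *Let $t\ge10$ and $w>0$. Let $X$ be a union of half-open cubes of one grid, with $|X|\le R^tw$. Then $X$ splits into unions of cubes $X_0,X_1,\dots,X_n$, with $n\le R^{Ct}$, such that:*

- *$N(X_0,\Omega)\le R^{-t}$ whenever $|\Omega|\le R^t/w$;*
- *for $j\ge1$ we have $|X_j|\ge R^{-Ct}w$, and $G_j=X_j-X_j$ satisfies $|G_j|\le R^{Ct}w$ and $G_j+G_j\prec_{Ct}G_j$.*

*Proof.* Suppose the part $Y$ of $X$ not yet used satisfies $\|1_Y*1_Y\|^2\ge R^{-11t}w^3$. Then $|Y|\ge R^{-4t}w$ and $\|1_Y*1_Y\|^2\ge R^{-14t}|Y|^3$. Apply the quoted theorem to the cubes of $Y$ and remove the resulting piece $X_j$. This process stops within $R^{Ct}$ steps, and (4) applies to the remainder. ∎

**Definition.** An *$a$-dual pair* $(G,S)$ consists of bounded open sets, symmetric about $0$, with $B_{1/R}\subset G\subset B_4$ and $B_1\subset S$, such that:

- **(D1)** $G+G\prec_aG$ and $S+S\prec_aS$;
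- **(D2)** $|G|\le R^av$, $|S|\le R^a/v$ and $N(G,S)\ge R^{-a}$;
- **(D3)** for every $h\ge1$, the set $G$ contains at least $R^{-a}h^{d/2}$ points that are $1/h$-separated.

**Lemma 7.** *There is an absolute constant $a$ with the following property. Every admissible $E$ splits into a set $E_0$ and at most $R^a$ pieces $X_j$. Each $X_j$ lies in a translate of $G_j$ for some $a$-dual pair $(G_j,S_j)$. For every admissible $F$ and $\rho\in[R,2R]$,*
$$\|1_FU_\rho1_{E_0}\|\le2R^{-10}.$$

*Proof.* Call a union of unit grid cubes a *test set* if its measure is at most $R^{10}/v$. Each $\rho F$ lies in a test set, and $\|1_FU_\rho1_{E_0}\|=N(E_0,\rho F)$.

Apply Lemma 6 to $E$ with $w=v$ and $t=10$. This gives at most $R^{t_1}$ pieces, with $t_1$ absolute. Form $E_0$ by adding to $X_0$ every piece with $N(X_j,\Omega)\le R^{-t_1-10}$ for all test sets $\Omega$. The stated bound follows.

For each remaining piece $X_j$, choose a test set $\Omega$ violating this inequality. Decompose $\Omega$ by Lemma 6 with $w=1/v$ and $t=t_1+11$. Then $N(X_j,\Omega_0)\le R^{-t_1-11}$, so $N(X_j,\Omega_i)\ge R^{-C}$ for some $i\ge1$.

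Put $G_j=X_j-X_j$ and $S_j=\Omega_i-\Omega_i$. These sets are open and satisfy (D1) and (D2). Property (D3) follows from (3) and $|X_j|\ge R^{-C}v$. ∎

The *distance* between dual pairs $(G,S)$ and $(G',S')$ is the least $t\ge0$ such that $G\prec_tG'$, $G'\prec_tG$, $S\prec_tS'$ and $S'\prec_tS$. It is a pseudometric.

**Lemma 8.** *Let $(G,S)$ and $(G',S')$ be $a$-dual pairs, and let $b\ge a$. Suppose that for some $z$ either $|G\cap(z+G')|\ge R^{-b}v$ or $|S\cap(z+S')|\ge R^{-b}/v$. Then the pairs are at distance at most $Cb$.*

*Proof.* In the first case put $Z=G\cap(z+G')$. Since $|G+Z|\le R^{2a}v$, the covering lemma gives
$$G\prec_{3b}Z-Z\subset G'+G'\prec_aG'.$$
Likewise $G'\prec_{4b}G$. Hence $|G-G'|\le R^{Cb}v$, and (5) gives $|S\cap(\xi+S')|\ge R^{-Cb}/v$ for some $\xi$. Now repeat the covering argument for $S$ and $S'$. The second case is symmetric. ∎

## 4. A dual pair has few resonances

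Fix an $a$-dual pair $(G,S)$. This section proves the following.

**Proposition 9.** *If $b\ge a$ and $d\ge(b/\varepsilon)^C$, then fewer than $R^\varepsilon$ integers $h\in[0,R]$ satisfy $hG\prec_bS$.*

Here $hG=\{hy:y\in G\}$.

### 4.1. An uncertainty inequality

By (D2) there is $\phi$ supported in $G$ with $\|\phi\|=1$ and $\int_S|\hat\phi|^2\ge R^{-2a}$. Therefore
$$1_S(\xi)\le R^{2a}\int_{S+S}|\hat\phi(\xi-\eta)|^2d\eta.\tag{6}$$

**Lemma 10.** *Let $L$ be an $m$-dimensional subspace with orthogonal projection $\pi_L$. Let $h\ge1$ and*
$$K=\{\xi:|\pi_L\xi|\le h,\ |\pi_{L^\perp}\xi|\le1\}.$$
*If $\pi_LG$ contains $n$ points that are $1/h$-separated, then $|S\cap(\xi+K)|\le R^{7a}h^m/n$ for every $\xi$.*

*Proof.* Choose an integrable $\chi\ge1_K$ such that $|\hat\chi|\lesssim h^m$ and $\hat\chi$ is supported in the slab $\Sigma=\{|\pi_Ly|\le1/(3h)\}$. By Schur's test,
$$\int_{\xi+K}|\hat\phi|^2\lesssim h^m\sup_y|G\cap(y+\Sigma)|.$$
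By hypothesis, $G+G$ contains $n$ disjoint translates of $G\cap(y+\Sigma)$. So the supremum is at most $|G+G|/n$. Now use (6) and $|G+G||S+S|\le R^{4a}$. ∎

Taking $L=\mathbb R^d$ and using (D3), we obtain for $h\ge1$
$$|S\cap B(\xi,h)|\le R^{8a}h^{d/2},\qquad|hG+B_1|\ge R^{-2a}h^{d/2}.\tag{7}$$

These bounds give an absorption property. *If $h\ge1$, $hG\prec_tS$, $Y\prec_{t'}S$, and $Y$ lies in a ball of radius $\lesssim h$, then*
$$Y\prec_{t+t'+Ca}hG+B_1.\tag{8}$$
Indeed, $Y+hG+B_1\prec_{t+t'+2a}S$, and this set lies in a ball of radius $\lesssim h$. By (7), its measure is at most $R^{t+t'+Ca}|hG+B_1|$. The covering lemma and (D1) give (8).

### 4.2. Many resonances generate an interval

For a large absolute constant $C_0$, define
$$\kappa(h)=C_0a+\min\{t\ge0:hG\prec_tS\}.$$
This function is even and has three properties:

- **(K1)** $\kappa(h)\le C_0a+1$ for $|h|\le1$;
- **(K2)** $\kappa(h+h')\le\kappa(h)+\kappa(h')$;
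- **(K3)** $\kappa(h_1h_2/h_3)\le\kappa(h_1)+\kappa(h_2)+\kappa(h_3)$ if $0\le h_1,h_2\le h_3$ and $h_3>0$.

The first follows from $G\subset B_4$ and $B_1\subset S$, and the second from (D1). The third follows from (K1) when $h_3<1$. When $h_3\ge1$, let $h_iG\prec_{t_i}S$. By (8),
$$h_1G\prec_{t_1+t_3+Ca}h_3G+B_1.$$
Multiply this by $h_2/h_3\le1$ and use $h_2G+B_1\prec_{t_2+a}S$ to obtain (K3).

The next proof uses the gap-or-density alternative for quotient sets, as in Guth–Katz–Zahl [GKZ].

**Lemma 11.** *Let $b\ge C_0a+1$. Suppose that $\kappa(h)\le b$ for at least $R^\varepsilon$ integers $h\in[0,R]$. Then there is $M\in[R^{\varepsilon^C},R]$ such that $\kappa\le\varepsilon^{-C}b$ on $[0,M]$.*

*Proof.* Put $\gamma=10^{-4}\varepsilon^3$ and $q=\lceil R^\gamma\rceil$. Let $n_i$ be the number of intervals $[kq^i,(k+1)q^i)$ containing one of the given integers. Then $n_i\ge R^{\varepsilon/3}$ for $i=\lceil\varepsilon/(2\gamma)\rceil$, and $n_i=1$ for $i>1/\gamma$. So $n_i/n_{i+1}\ge R^{\varepsilon\gamma/3}$ for some $i\ge\varepsilon/(2\gamma)$.

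Consequently, some interval of length $q^{i+1}$ contains a $q^i$-separated set of at least $q^{\varepsilon/4}$ of the given integers. Let $h_0\in[R^{\varepsilon/2},R]$ be the diameter of this set. Subtract its least element and divide by $h_0$, obtaining $A_0\subset[0,1]$.

We construct sets $A_j\subset[0,1]$ containing $0$ and $1$, and numbers $h_j>0$, such that:

- $A_j$ is $s_j$-separated, where $s_j=q^{-(3/2)^j}$;
- $\#A_j\ge q^{2^j\varepsilon/4}$;
- $\kappa(xh_j)\le b_j:=2\cdot32^jb$ for all $x\in A_j$.

These properties hold for $j=0$. Given $A_j$, put
$$D=(A_j-A_j)\cap[0,1],\qquad\Xi=\{p/p':p,p'\in D,\ p\le p',\ p'>0\}.$$
Note that $A_j\subset D$ and $0,1\in\Xi$. Also $\kappa(ph_j)\le2b_j$ for $p\in D$.

Suppose consecutive elements $p_1/p_1'$ and $p_2/p_2'$ of $\Xi$ are more than $4s_j^{1/2}$ apart. Their midpoint is $\theta=w/w'$, where $w=p_1p_2'+p_2p_1'$ and $w'=2p_1'p_2'$. It is at distance more than $2s_j^{1/2}$ from every quotient of differences of $A_j$. Hence the numbers $x+\theta y$, with $x,y\in A_j$, are distinct and $2s_j^{3/2}$-separated. Set
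$$A_{j+1}=\frac{A_j+\theta A_j}{1+\theta},\qquad h_{j+1}=(w+w')h_j\in[s_j^2h_j,\,4h_j].$$
An element of $h_{j+1}A_{j+1}$ equals $(xw'+yw)h_j$. This is a sum of four terms $pp'p''h_j$ with $p,p',p''\in D$. By (K3), each term has $\kappa\le8b_j$. So the three properties hold for $j+1$.

Since $\#A_j\le s_j^{-2}$, we always have $(4/3)^j\le8/\varepsilon$. The construction therefore stops at some $j$, where all gaps of $\Xi$ are at most $4q^{-1/2}$. At this stage
$$b_j\le\varepsilon^{-C}b,\qquad(3/2)^j\le64\varepsilon^{-2},\qquad s_j^4h_0\le h_j\le R^2.$$

Let $p_*$ be the least positive element of $D$ and put $h_*=p_*h_j$. Then $h_*\ge s_j^5h_0\ge q$ and $\kappa(h_*)\le2b_j$. Since $(p/p')h=(ph_j)h/(p'h_j)$, property (K3) gives
$$\kappa(\xi h)\le\kappa(h)+4b_j\qquad(\xi\in\Xi,\ 0\le h\le h_*).$$
Choose $\xi_0\in\Xi\cap[q^{-1/4},2q^{-1/4}]$. Multiplying $h_*$ by $\xi_0$ at most $C/\gamma$ times gives $M\in[q^{1/4},q^{1/2}]$ with $\kappa(M)\le Cb_j/\gamma$. A bound of the same form holds on $M\Xi$. Every point of $[0,M]$ is within $4$ of $M\Xi$, so (K1) and (K2) finish the proof. ∎

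### 4.3. An interval of resonances bounds the dimension

**Lemma 12.** *Let $b\ge a$, $0<\gamma\le1$ and $R^\gamma\le M\le R$. If $\kappa\le b$ on $[0,M]$, then $d\le(b/\gamma)^C$.*

*Proof.* Let
$$\Gamma=\{\theta x:0<\theta\le1,\ x\in MG+B_1\},$$
and let $\Gamma_n$ be its $n$-fold sumset. The set $\Gamma$ is open and symmetric, with $B_1\subset\Gamma\subset B_{5M}$. It lies in the union of the sets $hG+B_5$ over integers $0\le h\le M$. By (D1), (8) and (7), for $n$ independent of $R$ and $r\ge1$,
$$\Gamma_n\prec_{Cnb}S,\qquad\Gamma_n\prec_{Cnb}MG+B_1,\qquad|\Gamma_n\cap B(\xi,r)|\le R^{Cnb}r^{d/2}.\tag{9}$$
We shall find a subspace containing a large part of some $\Gamma_{2n}$ and contradict Lemma 10.

Let $X$ be uniform on $MG+B_1$, let $u$ be independent and uniform on $[0,1]$, and put
$$Z=e^{-u\sqrt{\log R}}X.$$
Then $Z\in\Gamma$. By (7), its density is at most $R^{3a}M^{-d/2}$. Uniformly for $\theta\in[\frac12,1]$, the laws of $Z$ and $\theta Z$ differ by $o(1)$ in total variation as $R\to\infty$.

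*Step 1: an entropy decrement.* This step uses the fibring argument of Gowers, Green, Manners and Tao [GGMT]. Let $H$ denote differential entropy.

A *system* $Y=(P\mid Q)$ of size $n$ consists of a linear form $P$ and a tuple $Q$ of linear forms in $n$ independent copies of $Z$. We require that each form be a sum of distinct variables and that all the forms together be linearly independent. Any $k$ linearly independent integer forms have joint density at most
$$(R^{3a}M^{-d/2})^k.\tag{10}$$
To see this, choose a nonzero $k\times k$ minor and condition on the other variables. In particular, all entropies below are finite.

Put $H(Y)=H(P\mid Q)$. Using disjoint sets of variables for different systems or copies, define
$$Y\oplus Y'=(P+P'\mid Q,Q'),\qquad Y^\flat=(P_1\mid P_1+P_2,Q_1,Q_2),$$
where $(P_1\mid Q_1)$ and $(P_2\mid Q_2)$ are copies of $Y$. These are again systems. For $T=(P'\mid Q')$ put
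$$c(Y,T)=H(Y\oplus T)-H(Y)=I(P';P+P'\mid Q,Q')\ge0.$$
The data processing inequality gives $c(Y\oplus Y',T)\le c(Y,T)$.

Take two copies each of $Y$ and $T$, and condition throughout on all their tuples $Q_i,Q_i'$. Write $\Sigma=P_1+P_2$ and $\Sigma'=P_1'+P_2'$. The chain rule gives
$$2H(Y)=H(\Sigma)+H(P_1\mid\Sigma),$$
$$\begin{aligned}2H(Y\oplus T)&=H(\Sigma+\Sigma')+H(P_1+P_1'\mid\Sigma+\Sigma')\\&\ge H(\Sigma+\Sigma')+H(P_1+P_1'\mid\Sigma,\Sigma').\end{aligned}$$
Subtracting, we get $2c(Y,T)\ge c(Y\oplus Y,T\oplus T)+c(Y^\flat,T^\flat)$. Moreover,
$$c(Y\oplus Y,T\oplus T)=c(Y\oplus Y,T)+c(Y\oplus Y\oplus T,T)\ge2c(Y\oplus Y\oplus T,T).$$
So one of the pairs $(Y\oplus Y\oplus T,T)$ and $(Y^\flat,T^\flat)$ has $c$ at most $\frac23c(Y,T)$. The larger of the two sizes at most triples.

Start with $Y$ and $T$ both equal to $Z$, with empty tuples. By (9) and (10), initially $c(Y,T)\le Cb\log R\le(Cb/\gamma)\log M$. Iterating, we obtain systems $Y=(P\mid Q)$ and $T=(P'\mid Q')$ of size at most
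$$n\le(b/\gamma)^C$$
with $c(Y,T)\le\frac1{25}\log M$.

*Step 2: dilation and conditioning.* Multiply all variables of $T$ by $\theta\in[\frac12,1]$. This changes the joint law by $o(1)$ in total variation.

The conditional entropies in question are differences of entropies of densities that are bounded by $R^D$ and supported on volume at most $R^D$, with $D$ independent of $R$. For two such densities $p,q$, the entropies differ by $\lesssim1+\|p-q\|_1\log R$. Indeed, $t\log t$ has Lipschitz constant $\lesssim\log R$ on $[R^{-2D},R^D]$, and smaller values of $t$ contribute $o(1)$. Thus, for every such $\theta$,
$$H(P+\theta P'\mid Q,Q')-H(P\mid Q)\le\tfrac1{20}\log M.$$

Now let $\theta$ be uniform on $[\frac12,1]$. For fixed values of $Q,Q'$, the corresponding entropy difference is nonnegative. By Markov's inequality, its average over $\theta$ is at most $\frac1{10}\log M$ with probability at least $\frac12$. If $Q'$ has $k<n$ components, then with probability at least $\frac9{10}$ its density at the sampled value is at least $\frac1{10}|\Gamma_n|^{-k}$.

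Fix values of $Q,Q'$ with both properties, and from now on give $P,P'$ their conditional laws. They are independent, take values in $\Gamma_n$, and have densities $p,p'$. By (9) and (10),
$$\mathbb E_\theta\big[H(P+\theta P')-H(P)\big]\le\tfrac1{10}\log M,\qquad p'\le R^{Cn^2b}M^{-d/2}.\tag{11}$$

*Step 3: long sums often stay in $\Gamma_{2n}$.* Let $P''$ be an independent copy of $P'$. Let $\mathcal T$ be convolution with the law of $\theta(P'-P'')$. Its Fourier multiplier is nonnegative, so $\mathcal T$ is a positive operator.

For fixed $\theta$, let $q_\theta$ be the density of $P+\theta P'$. Cauchy–Schwarz against $\sqrt{q_\theta}$, followed by Jensen's inequality, gives
$$\int\Big(\mathbb E\sqrt{p(z-\theta P')}\Big)^2dz\ge\bigg(\mathbb E\sqrt{\frac{q_\theta(P+\theta P')}{p(P)}}\bigg)^2\ge e^{H(P)-H(P+\theta P')}.$$
Averaging in $\theta$ and using (11), we obtain $\langle\mathcal T\sqrt p,\sqrt p\rangle\ge M^{-1/10}$. By positivity and the spectral theorem, $\langle\mathcal T^m\sqrt p,\sqrt p\rangle\ge M^{-m/10}$ for every $m$.

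The inner product of $\sqrt p$ with its translate by $z$ is at most $1_{\Gamma_{2n}}(z)$. So if $\theta_i$ and $u_i$ are independent copies of $\theta$ and $P'-P''$, then
$$\mathbb P(\theta_1u_1+\dots+\theta_mu_m\in\Gamma_{2n})\ge M^{-m/10}.\tag{12}$$

*Step 4: the contradiction.* Suppose $\gamma d\ge C'n^2b$, where $C'$ is a sufficiently large absolute constant. Put $m=\lfloor d/10\rfloor$.

Within $B_{5nM}$, the $M^{9/10}$-neighbourhood of an affine subspace of dimension less than $m$ is covered by $\lesssim M^{m/10}$ balls of radius $M^{9/10}$. By (9) and (11), the probability that some $u_i$ lies within $M^{9/10}$ of the span of its predecessors is therefore at most
$$R^{Cn^2b}M^{m/10-d/20}\le\tfrac12M^{-m/10}.$$
Hence we can fix $u_1,\dots,u_m$, each at distance at least $M^{9/10}$ from the span of its predecessors, so that the event in (12) has probability at least $\frac12M^{-m/10}$ in $(\theta_1,\dots,\theta_m)$.

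Let $L$ be their span. The map $(\theta_i)\mapsto\sum\theta_iu_i$ has Jacobian at least $M^{9m/10}$, so
$$\operatorname{vol}_m(\Gamma_{2n}\cap L)\gtrsim M^{4m/5}.$$
Let $K$ be as in Lemma 10, with $h=10nM$. We draw two conclusions from (9).

First, $|\Gamma_{2n+1}\cap K|\gtrsim M^{4m/5}$ and $\Gamma_{2n+1}\prec_{Cnb}S$. So $|S\cap(\xi+K)|\ge R^{-Cnb}M^{4m/5}$ for some $\xi$.

Second, $\Gamma_{2n}\cap L$ is covered by $R^{Cnb}$ translates of $\pi_L(MG+B_1)$. So $\pi_LG$ contains at least $R^{-Cnb}M^{4m/5}$ points that are $1/M$-separated.

Lemma 10 now gives $M^{8m/5}\le R^{Cnb}M^m$, and hence $\gamma m\le Cnb$. This contradicts the assumption on $d$. Therefore $d<C'n^2b/\gamma\le(b/\gamma)^C$. ∎

*Proof of Proposition 9.* If $hG\prec_bS$, then $\kappa(h)\le Cb$. If there were $R^\varepsilon$ such integers, Lemmas 11 and 12 would bound $d$ by a fixed power of $b/\varepsilon$. ∎

## 5. Proof of Proposition 4

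### 5.1. Orthogonality for one dual pair

**Lemma 13.** *Let $(G,S)$ be an $a$-dual pair, $b\ge a$ and $d\ge(b/\varepsilon)^C$. Suppose that $\Omega_\rho\prec_bS$ for each $\rho$. Then for all $f\in L^2(\mathbb R^d)$,*
$$\sum_\rho\|1_{\Omega_\rho}W_\rho f\|^2\lesssim R^\varepsilon\|f\|^2.$$

*Proof.* Put
$$\lambda(h)=\sup_\xi\|1_{\xi+S}W_h\mathcal F^{-1}1_S\|,\qquad z(h)=\sup_\xi|\{y\in G:hy\in\xi+S\}|.$$
Let $\phi$ be as in (6), and let $K_\eta$ be convolution with $\phi(y)e^{2\pi i\eta\cdot y}$. Expanding the square in the phase gives
$$|W_hK_\eta f(\xi)|\le\int|\phi(y)|\,|W_hf(\xi-hy)|\,dy.$$
By Cauchy–Schwarz and Fubini,
$$\|1_{\xi+S}W_hK_\eta\|^2\le\|\phi\|_1\sup_\zeta\int_{hy\in\zeta+S}|\phi(y)|\,dy\le|G|^{1/2}z(h)^{1/2}.$$
Inequality (6) says that $\mathcal F^{-1}1_S\mathcal F\le R^{2a}\int_{S+S}K_\eta K_\eta^*\,d\eta$. Therefore
$$\lambda(h)^4\le R^{4a}|S+S|^2|G|\,z(h)\le R^{9a}z(h)/v.$$

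Suppose $\lambda(h)\ge R^{-2b-1}$. Then some $Z\subset G$ with $|Z|\ge R^{-Cb}v$ has $hZ$ inside a translate of $S$. The covering lemma gives $G\prec_{Cb}Z-Z$, so $hG\prec_{Cb}S$. By Proposition 9, this happens for at most $2R^\varepsilon$ integers $h\in[-R,R]$.

Consider the operator $Af=(1_{\Omega_\rho}W_\rho f)_\rho$. The $(\rho,\rho')$ block of $AA^*$ is $1_{\Omega_\rho}W_{\rho-\rho'}\mathcal F^{-1}1_{\Omega_{\rho'}}$. Since $W_h\mathcal F^{-1}$ commutes with translations, this block has norm at most $\min\{1,R^{2b}\lambda(\rho-\rho')\}$. Schur's test gives $\|AA^*\|\lesssim R^\varepsilon$. ∎

### 5.2. Clusters

From now on, $a$ is the absolute constant of Lemma 7. The distance between two pieces of an admissible set means the distance between their dual pairs. A *$(D,s)$-class* is a family of pieces divided into *clusters* of diameter at most $D$, with pieces in different clusters at distance greater than $s$.

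The next lemma is a standard ball-growing argument; compare [LS].

**Lemma 14.** *The pieces can be partitioned into $\lesssim R^\varepsilon\log R$ classes in either of the following ways.*

*(i) Given $s>0$, each class is a $(2sa/\varepsilon,\,s)$-class.*

*(ii) Given $\Lambda\ge1$, each class is an $(r,\Lambda r)$-class for some $r\in[a,\,4a(4\Lambda+5)^{a/\varepsilon}]$ depending on the class.*

*Proof.* Let $\mathcal N(j,t)$ be the set of pieces within distance $t$ of the piece $j$. Recall that there are at most $R^a$ pieces.

(i) Choose a piece $j$. There is $0\le k\le a/\varepsilon$ with $\#\mathcal N(j,(k+1)s)\le R^\varepsilon\#\mathcal N(j,ks)$. Make the smaller ball a cluster, delete the larger ball, and continue in the remaining set. The resulting clusters form a class containing a fraction at least $R^{-\varepsilon}$ of the pieces. Repeat with the pieces not yet placed in a class.

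(ii) Put $r_k=a(4\Lambda+5)^k$. Each $j$ has an index $0\le k\le a/\varepsilon$ with $\#\mathcal N(j,r_{k+1})\le R^\varepsilon\#\mathcal N(j,r_k)$. Group the pieces by $k$ and by the dyadic size of $\#\mathcal N(j,r_k)$. There are $\lesssim\log R$ groups.

In each group choose a maximal set of centres at mutual distances greater than $2r_k$. Assign each piece of the group to a centre within distance $2r_k$. This gives clusters of diameter at most $r=4r_k$.

The $r_k$-balls about the centres are disjoint, and their sizes agree within a factor $2$. So at most $2R^\varepsilon$ centres lie within $(4\Lambda+4)r_k$ of any given centre. Colour the centres with at most $2R^\varepsilon$ colours so that centres within this distance receive different colours. Each colour gives an $(r,\Lambda r)$-class. ∎

**Lemma 15.** *There is an absolute constant $C_1$ with the following property. Let $b\ge a$, $s\ge C_1b$ and $d\ge((b+D)/\varepsilon)^C$. Let $f$ be supported on the pieces of one $(D,s)$-class. For any measurable sets $V_\rho$ with $|V_\rho|\le R^bv$,*
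$$\sum_\rho\|1_{V_\rho}U_\rho f\|^2\lesssim R^\varepsilon\|f\|^2.$$

*Proof.* Let $\|f\|=1$ and $\Omega_\rho=\rho V_\rho$. Then $|\Omega_\rho|\le R^{b+1}/v$ and $\|1_{V_\rho}U_\rho f\|=\|1_{\Omega_\rho}W_\rho f\|$.

Fix $\rho$ and a piece $j$. As long as some translate of $S_j$ contains measure at least $R^{-10a}/v$ of what remains of $\Omega_\rho$, remove that part. The union $\Omega_{\rho,j}$ of the removed parts satisfies $\Omega_{\rho,j}\prec_{12b}S_j$. Applying (5) with $(X',\Omega')=(G_j,S_j)$ gives
$$N(X_j,\Omega_\rho\setminus\Omega_{\rho,j})^2\le R^{2a}|G_j+G_j|\,R^{-10a}/v\le R^{-6a}.$$

For a cluster $J$, let $f_J$ be the restriction of $f$ to its pieces, and put $\Omega_{\rho,J}=\bigcup_{j\in J}\Omega_{\rho,j}$. Summing the last bound over the pieces gives
$$\Big\|1_{\Omega_\rho}W_\rho f-\sum_J1_{\Omega_{\rho,J}}W_\rho f_J\Big\|\le R^{-2a}.$$

If $j,j'$ lie in different clusters, Lemma 8 gives $|\Omega_{\rho,j}\cap\Omega_{\rho,j'}|\le R^{24b-s/C}/v$. Also $\|W_\rho f_J\|_\infty^2\le\|f\|_1^2\le R^7v$. When $C_1$ is large, the cross terms between clusters therefore total at most $R^{-10}$. Hence
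$$\|1_{\Omega_\rho}W_\rho f\|^2\lesssim\sum_J\|1_{\Omega_{\rho,J}}W_\rho f_J\|^2+R^{-10}.$$
For any fixed $j\in J$ we have $\Omega_{\rho,J}\prec_{13b+D}S_j$. Sum over $\rho$, apply Lemma 13 to each cluster, and use $\sum_J\|f_J\|^2=1$. ∎

*Proof of Proposition 4(i).* By Lemma 7 we may discard $E_0$. Apply Lemma 14(i) with $s=C_1a$. Then apply Lemma 15 to each class with $b=a$ and $V_\rho=F$. This requires only $d\ge\varepsilon^{-C}$. Cauchy–Schwarz over the classes gives the bound $\lesssim R^{2\varepsilon}\log R\,\|f\|^2$. ∎

### 5.3. The bilinear estimate

*Proof of Proposition 4(ii).* Discard $E_0$ and $F_0$, using Lemma 7 and the symmetry of $\mathcal B_\rho$. Apply Lemma 14(ii) to both sets, with a large absolute constant $\Lambda\ge10C_1$.

By Cauchy–Schwarz over the classes, it suffices to prove $\sum_\rho|\mathcal B_\rho(f,g)|\lesssim R^\varepsilon$ when $f$ and $g$ have norm one and each is supported on one class. Let $r'$ be the parameter of the class of $f$, and $r$ that of $g$. Both are at most $e^{C/\varepsilon}$. By symmetry we may assume $r\le r'$.

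For each cluster $J$ in the class of $g$, let $F_J$ be the union of its pieces. Let $G_J=G_j$ for one chosen $j\in J$. Then $F_J\prec_{a+r}G_J$. Define the de la Vallée Poussin function
$$\psi_J=|G_J|^{-1}\,1_{F_J+G_J}*1_{G_J}.$$
It takes values in $[0,1]$ and equals $1$ on $F_J$. It vanishes outside $F_J^+=F_J+G_J+G_J$, and $F_J^+\prec_{4r}G_J$. By Cauchy–Schwarz and Plancherel,
$$\|\hat\psi_J\|_1\le\big(|F_J+G_J|/|G_J|\big)^{1/2}\le R^{2r}.$$
Put $\psi=\sum_J\psi_J$ and $F^+=\bigcup_JF_J^+$. Then
$$0\le\psi\le R^a,\qquad\|\hat\psi\|_1\le R^{3r},\qquad|F^+|\le R^{6r}v.$$

Let $O$ be the set of points lying in at least two of the sets $F_J^+$. For $\Lambda$ large, Lemma 8 gives $|O|\le R^{2a+8r-\Lambda r/C}v\le R^{-10r}v$. Since $\|U_\rho f\|_\infty^2\le R^8/v$, we have
$$R^a\|1_OU_\rho f\|\le R^{-10}.$$
Outside $O$ we have $\psi\le1$ and $\psi g=g$. So the function $f_\rho=U_\rho^{-1}(\psi U_\rho f)$ satisfies
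$$|\mathcal B_\rho(f,g)-\mathcal B_\rho(f_\rho,g)|\le R^{-10},\qquad\|f_\rho\|\le\|1_{F^+}U_\rho f\|+R^{-10}.\tag{13}$$

Next we show that $f_\rho$ is again concentrated on a small set. Since $W_\rho f_\rho=\psi(\cdot/\rho)W_\rho f$, Young's inequality gives
$$\|f_\rho\|_1\le\|\hat\psi\|_1\|f\|_1\le R^{4r}v^{1/2}.$$
Thus $V_\rho=\{|f_\rho|>R^{-6r}v^{-1/2}\}$ has measure at most $R^{10r}v$, and the $L^2$ norm of $f_\rho$ outside $V_\rho$ is at most $R^{-r}$. Using $\mathcal B_\rho(f_\rho,g)=\int f_\rho\,U_\rho g$ and (13), we obtain
$$|\mathcal B_\rho(f,g)|\le\|1_{F^+}U_\rho f\|\,\|1_{V_\rho}U_\rho g\|+3R^{-10}.$$

Sum over $\rho$ and apply Cauchy–Schwarz. Lemma 15 applies to both factors with $b=10r$, because $\Lambda r'\ge\Lambda r\ge C_1b$. Its condition on the dimension holds when $d\ge e^{C/\varepsilon}$. ∎

## 6. Proofs of the theorems

*Proof of Theorem 2.* We may assume $R$ is large. Let $Q(x)$ be the grid cube of side $1/R$ containing $x$. Put $\bar\mu(x)=R^d\mu(Q(x))$ and $\bar\nu(x)=R^d\nu(Q(x))$.

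For $x'\in Q(x)$ and $y'\in Q(y)$, write $t=\rho/R$, $u=R(x-x')$ and $w=R(y-y')$. Then
$$e^{\pi i\rho|x-y|^2}=e^{\pi i\rho|x'-y'|^2}\,e^{\pi it\,(2(x'-y')\cdot(u-w)+|u-w|^2/R)}.$$
The last factor is smooth in the bounded variables $(t,x',y',u,w)$, uniformly in $R$. Multiply it by a cutoff and expand it in a Fourier series. The coefficients are absolutely summable, uniformly in $R$, and each term separates the variables.

Now average over $x'\in Q(x)$ and $y'\in Q(y)$; for (2), take the average over $x'$ after squaring. This reduces (1) and (2) to estimating, respectively,
$$R^{-d/2}\int_R^{2R}|\mathcal B_\rho(f,g)|\,d\rho\qquad\text{and}\qquad R^{-d}\int_R^{2R}\!\!\int|U_\rho f|^2\,\bar\nu\,dx\,d\rho,\tag{14}$$
where $|f|\le\bar\mu$ and $|g|\le\bar\nu$, and $f,g$ do not depend on $\rho$.

We have $\bar\mu\lesssim R^{d-\alpha}$, so $\|f\|^2\lesssim R^{d-\alpha}\|\mu\|$. Let $E=\{\bar\mu\ge R^{d/2-4}\}$. For $1/R\le r\le1$,
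$$|E\cap B(x,r)|\lesssim R^4v\,r^\alpha\le R^5v\,r^{d/2}.$$
For $r>1$, condition (3) follows from $|E|\lesssim R^4v$, and for $r<1/R$ it is trivial. So $E$ is admissible.

Outside $E$ we have $\bar\mu\le R^{-3}R^{d-\alpha}$. Hence $\|f1_{E^c}\|^2\le R^{-3}R^{d-\alpha}\|\mu\|$. Define $F$ from $\bar\nu$ in the same way. By unitarity, the contributions of $E^c$ and $F^c$ to (14) are smaller than the claimed bounds.

For the remaining contributions, apply Proposition 4 and integrate over the cosets of $\mathbb Z$. Taking $\varepsilon=C/\log d$ in part (ii) gives (1). Taking $\varepsilon=d^{-1/C}$ in part (i) gives (2). ∎

*Proof of Theorem 1.* By Frostman's lemma, after a similarity $E$ contains the support of a nonzero $\alpha$-measure $\mu$, where $\alpha\le\frac d2+1$ exceeds the relevant threshold.

Let $\tau$ be the image of $\mu\times\mu$ under $(x,y)\mapsto|x-y|^2$. If $\alpha>\frac d2+\varepsilon_d$, summing (1) over dyadic $R$ gives $\hat\tau\in L^1$. So $\tau$ has a nonzero continuous density, and its support contains an interval. This proves (a).

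Let $\tau_x$ be the image of $\mu$ under $y\mapsto|x-y|^2$. By (2), whenever $t<2\alpha-d-\eta_d$,
$$\int|\hat\tau_x(\rho)|^2(1+|\rho|)^t\,d\rho<\infty\quad\text{for $\mu$-almost every }x.$$
In case (b) we may take $t=0$, so $\tau_x$ has an $L^2$ density. In case (c) we may take $t>1$, so $\hat\tau_x\in L^1$ and the density is continuous. ∎

*Proof of Theorem 3.* Let $\sigma$ be surface measure on the unit sphere. Then $\sigma_\mu(r)=\iint\hat\sigma(r(x-y))\,d\mu\,d\mu$. For $\alpha<\frac d2-1$, the claim follows from $|\hat\sigma(z)|\lesssim(1+|z|)^{-(d-1)/2}$. So assume $\alpha\ge\frac d2-1$.

Split the integral smoothly into the region $|x-y|\lesssim1/r$ and the dyadic regions $|x-y|\approx\ell$, with $1/r\le\ell\lesssim1$. The first region contributes $\lesssim r^{-\alpha}$.

Fix $\ell$ and put $R=r\ell$. Divide space into cubes of side $\ell$. Each cube $Q$ interacts with $\lesssim1$ cubes $Q'$. Rescale each such pair into the unit ball. The two restrictions of $\mu$ become $\alpha$-measures after division by a factor comparable to $\ell^\alpha$.

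In the new variables, the standard asymptotics of $\hat\sigma$ show that the kernel is $\Phi(|x-y|^2)$, where
$$\Phi(t)=R^{-(d-1)/2}\sum_\pm a_\pm(t)e^{\pm ic_dR\sqrt t}.$$
Here $c_d>0$, and the amplitudes $a_\pm$ are uniformly smooth and supported in a fixed compact subset of $(0,\infty)$.

Write $\Phi(t)=\int k(\rho)e^{\pi i\rho t}d\rho$. Stationary phase gives $|k(\rho)|\lesssim R^{-d/2}$ for $|\rho|\approx R$. Elsewhere $|k(\rho)|\lesssim_N(R+|\rho|)^{-N}$ for every $N$. By (1), the pair $Q,Q'$ contributes
$$\lesssim\ell^\alpha R^{-d/2}R^{d/2-\alpha+\varepsilon_d}\big(\mu(Q)\mu(Q')\big)^{1/2}=r^{-\alpha}(r\ell)^{\varepsilon_d}\big(\mu(Q)\mu(Q')\big)^{1/2}.$$
Summing over $Q,Q'$ and $\ell$ proves the decay estimate. The statement about Mattila's integral follows immediately.

Finally, choose nonzero Frostman measures $\mu$ on $A$ and $\nu$ on $B$ with exponents satisfying $\alpha+\beta>d+\varepsilon_d$. Exchanging the sets and lowering $\alpha$ if necessary, we may assume $\alpha\le\frac d2+1$. Since $\int_{B_R}|\hat\nu|^2\lesssim R^{d-\beta}$,
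$$\int_{O(d)}\!\int|\hat\mu(g\xi)|^2|\hat\nu(\xi)|^2\,d\xi\,dg\lesssim\int(1+|\xi|)^{-\alpha+\varepsilon_d}|\hat\nu(\xi)|^2\,d\xi<\infty.$$
So for almost every $g$, the image of $\mu\times\nu$ under $(x,y)\mapsto x-gy$ has an $L^2$ density. Hence $|A-gB|>0$. ∎
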